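\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\al}{{\mathfrak A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\me}[3]{\langle #1|#2|#3\rangle}
\newcommand{\pf}{\noindent{\it Proof}\quad}
\newcommand{\epf}{\hfill$\square$\medskip}
\begin{document}
\begin{center}
{\Large\bf Validity and Failure of the Large Deviation Principle\\[1mm]
in Quantum Spin Systems}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip
\begin{abstract}
Ogata's large deviation theorem for quantum spin chains is extended to
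interactions and observables of infinite range, at every temperature.
For general many-body observables our decay condition is sharp.
In dimension two and higher, we show that the principle is false even for
finite range interactions. It fails for some local observable in every
faithful product state other than the trace, and it fails for a one-site
observable in a KMS-state.
\end{abstract}
\bigskip
\hrule
\bigskip

\section{Introduction}
Gibbs states of classical lattice systems obey the large deviation principle
in every dimension and at every temperature. The quantum theory has advanced
one case at a time. Neto\v{c}n\'y and Redig \cite{nr} treated one-site
observables at high temperature. Lenci and Rey-Bellet \cite{lr} obtained upper
bounds for general observables, at high temperature and on the chain. Hiai,
Mosonyi and Ogawa \cite{hmo} studied $C^*$-finitely correlated states.
Ogata \cite{og} then proved the full principle on the chain, in KMS-states and
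$C^*$-finitely correlated states, when all the interactions involved have
finite range. Ogata and Rey-Bellet \cite{or} proved it in asymptotically
decoupled states, for classical observables in any dimension and for finite
range observables in dimension one.

Two questions remain. One is how far the finite range condition can be relaxed
on the chain. The other, raised in \cite{og}, is whether the principle
survives in higher dimension, for general observables or away from high
temperature. Recent work touches both. Scandi and Alhambra \cite{sa},
improving on \cite{pp}, showed that the complex time evolution of a chain is
entire for exponentially decaying $k$-body interactions, and that it can be
singular for stretched exponential decay. Pettinari \cite{pe} and Wesle
\cite{we} showed that KMS-states in dimension two need not be weakly Gibbsian.
This removes a tool for proving the principle, but does not decide whether the
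principle holds. We extend Ogata's theorem to infinite range, and we answer
the second question in the negative.

\medskip
Let $\al_{\Z^\nu}$ be the quasi-local $C^*$-algebra with one-site algebra
$M_d({\mathbb C})$, local algebras $\al_X$ and translations $\gamma_x$.
An interaction $\Phi$ assigns a self-adjoint $\Phi(X)\in\al_X$ to each finite
nonempty $X\subset\Z^\nu$. All our interactions are translation invariant.
We write
\[
H_\Phi(\Lambda):=\sum_{X\subset\Lambda}\Phi(X),\qquad \Lambda_n:=[1,n]^\nu .
\]
Given a state $\omega$, let $\mu_n$ be the distribution of
$n^{-\nu}H_\Phi(\Lambda_n)$ in $\omega$. The sequence $\{\mu_n\}$ satisfies
the large deviation principle if there is a lower semicontinuous
$I:\R\to[0,\infty]$ such that
\[
\limsup_{n\to\infty} n^{-\nu}\log\mu_n(C)\le-\inf_C I,\qquad
\liminf_{n\to\infty} n^{-\nu}\log\mu_n(O)\ge-\inf_O I
\]
for all closed sets $C$ and all open sets $O$. The rate function $I$ is good
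if its level sets are compact.

Put $\tow(1)=2$ and $\tow(i+1)=2^{\tow(i)}$. Let $\log^*r$ be the least
$i\ge1$ with $r\le\tow(i)$.
\begin{defn}
An interaction $\Phi$ on $\Z$ is admissible if, for some $a>0$, one of the
following conditions holds.
\begin{description}
\item[(E1)] $\sum_{X\ni0}e^{a\diam X+\lambda|X|}\|\Phi(X)\|<\infty$ for every
$\lambda>0$.
\item[(E2)] There is $k$ such that $\Phi(X)=0$ whenever $|X|>k$, and
\[
\sum_{X\ni0}\exp\Big(\frac{a\diam X}{\log^*\diam X}\Big)\|\Phi(X)\|<\infty .
\]
\end{description}
\end{defn}
Exponentially decaying $k$-body interactions satisfy both conditions, and for
them the basic estimate of Section \ref{time} is due to \cite{sa}.
Condition (E1) also allows unboundedly many bodies, and (E2) allows decay
slower than every exponential.

\paragraph{KMS-states}
An admissible interaction $\Psi$ generates a dynamics $\tau_\Psi$. A
$(\tau_\Psi,\beta)$-KMS state is one for which
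$\omega(A\tau_\Psi^{i\beta}(B))=\omega(BA)$ on entire analytic elements.
The surface energy of $\Psi$ is bounded, so this state is unique \cite{ar2}.
Hence it is translation invariant, and it is the limit of the local Gibbs
states \cite[Section 6.2]{br}.
\begin{thm}\label{tkms}
Let $\Psi$ and $\Phi$ be admissible, let $\beta\in\R$, and let $\omega$ be the
$(\tau_\Psi,\beta)$-KMS state. Then $\{\mu_n\}$ satisfies the large deviation
principle with a good rate function.
\end{thm}

\paragraph{Finitely correlated states}
Let $\cal B$ be a finite dimensional $C^*$-algebra,
${\cal E}:M_d({\mathbb C})\otimes{\cal B}\to{\cal B}$ a unital completely
positive map, and $\rho$ a faithful state on $\cal B$ that is invariant under
$\hat{\cal E}(b):={\cal E}(1\otimes b)$. The $C^*$-finitely correlated state
generated by this triple \cite{fnw} is given by
\begin{equation}\label{fcs}
\omega(A_1\otimes\cdots\otimes A_n)
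=\rho\big({\cal E}(A_1\otimes{\cal E}(A_2\otimes\cdots{\cal E}(A_n\otimes1)))\big).
\end{equation}
\begin{thm}\label{tfc}
Let $\omega$ be $C^*$-finitely correlated and let $\Phi$ be admissible. Then
$\{\mu_n\}$ satisfies the large deviation principle with a good rate function.
\end{thm}

\paragraph{Sharpness on the chain}
A faithful translation invariant product state is both $C^*$-finitely
correlated and the KMS-state of a one-site interaction. Thus the next result
shows that neither exponent in condition (E1) on $\Phi$ can be weakened, in
either theorem.
\begin{thm}\label{topt}
Let $\lambda_0>0$, and let $w\ge0$ be a nondecreasing function with
$w(r)/r\to0$. Each of the following two classes contains an interaction $\Phi$
on $\Z$ for which the large deviation principle fails in some faithful
translation invariant product state:
\begin{description}
\item[(i)] $\sum_{X\ni0}e^{\lambda_0(\diam X+|X|)}\|\Phi(X)\|<\infty$;
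\item[(ii)] $\sum_{X\ni0}e^{w(\diam X)+\lambda|X|}\|\Phi(X)\|<\infty$ for
every $\lambda>0$.
\end{description}
\end{thm}
These examples use unboundedly many bodies. We do not know whether (E2) is
sharp. In particular, two-body interactions with power law decay are not
settled here.

\paragraph{Higher dimensions}
In the trace, the principle holds for every finite range observable in every
dimension (see \cite{or}). No other faithful product state has this property.
\begin{thm}\label{tprod}
Let $\nu\ge2$, and let $\omega$ be any faithful translation invariant product
state other than the trace. Then there is a finite range interaction $\Phi$
for which $\{\mu_n\}$ does not satisfy the large deviation principle.
\end{thm}
The theorem applies to free spins $\frac12$ in a nonzero magnetic field, at
arbitrarily high temperature. Its observable exploits the terms at the boundary
of $\Lambda_n$. The last example has no such terms.
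\begin{thm}\label{tone}
Let $\nu=2$. There are $d$, a finite range interaction $\Psi$ and a projection
$P\in\al_{\{0\}}$ such that, in every $(\tau_\Psi,1)$-KMS state, the
distributions of $n^{-2}\sum_{x\in\Lambda_n}\gamma_x(P)$ do not satisfy the
large deviation principle.
\end{thm}

\medskip
All five theorems are proved through the functions
\begin{equation}\label{mgf}
Z_n(\alpha):=\omega\big(e^{\alpha H_\Phi(\Lambda_n)}\big),\qquad
f(\alpha):=\lim_{n\to\infty}n^{-\nu}\log Z_n(\alpha).
\end{equation}
Our measures $\mu_n$ are supported in a fixed compact interval, so the
following classical results apply \cite[Theorems 2.3.6 and 4.3.1]{dz}.
\begin{thm}[G\"artner--Ellis; Varadhan]\label{ge}
If $f$ exists and is differentiable on $\R$, then $\{\mu_n\}$ satisfies the
large deviation principle with the good rate function
$I(x)=\sup_\alpha(\alpha x-f(\alpha))$. If $\{\mu_n\}$ satisfies the large
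deviation principle, then $f(\alpha)$ exists for every $\alpha$.
\end{thm}
For the counterexamples we show that the limit (\ref{mgf}) does not exist.
A two-dimensional example extends to $\nu>2$: put an independent copy on each
plane parallel to the first two axes. This does not change
$n^{-\nu}\log Z_n$. In particular, Theorem \ref{tone} gives a counterexample
in every dimension $\nu\ge2$.

On the chain we follow \cite{lr,hmo,og,or} in using Araki's expansionals
\cite{ar1} and a factorization property of the state. The new ingredients are
a multiscale bound on the complex time evolution, and a proof of
differentiability that needs no transfer operator. The counterexamples use
Bouch's idea \cite{bo} that a fractal tree can be swept in bounded imaginary
time at a cost only exponential in its size. This idea, combined with
positivity of matrix elements, also underlies \cite{pe,we}. What we add is a
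dynamics in which the sweep cannot be started by a local change of the initial
configuration, so that it can be switched on and off by the size of the box.
Size dependent behaviour produced by tiling rules goes back to \cite{gi}, and
the counters in Appendix \ref{applab} are of the kind used in \cite{rw}.

Section \ref{time} contains the bound on the complex time evolution.
Theorems \ref{tkms} and \ref{tfc} are proved in Sections \ref{kms} and
\ref{finite}. Section \ref{graphs} introduces the constrained dynamics, which
gives Theorems \ref{tprod}, \ref{tone} and \ref{topt} in Sections \ref{prod},
\ref{one} and \ref{opt}. Two combinatorial lemmas are proved in the
appendices.

\section{Complex time evolution}\label{time}
In Sections \ref{time}--\ref{finite} we take $\nu=1$. An admissible
interaction satisfies
\[
\|\Phi\|_\lambda:=\sum_{\min X=0}(1+\diam X)e^{\lambda|X|}\|\Phi(X)\|<\infty
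\qquad\text{for all }\lambda .
\]
\begin{thm}\label{entire}
Let $\Phi$ be admissible and $T>0$. There is $\lambda>0$ such that
\[
\|e^{zH}Qe^{-zH}\|\le e^{\lambda|S|}\|Q\|,\qquad |z|\le T,
\]
for every finite $S$, every $Q\in\al_S$, and every sum $H$ of terms $\Phi(X)$
over finitely many distinct sets $X$.
\end{thm}
\pf
Put $\phi(X):=2\|\Phi(X)\|$. We first choose integers $r_1<\dots<r_J$, numbers
$\varepsilon_j>0$ and a finite function $C(\lambda)$ such that, with
$\lambda_j:=\sum_{i\le j}\varepsilon_ir_i$ and $\lambda_0:=0$,
\begin{gather}
\sum_{\min X=0}(1+\diam X)\,\phi(X)\,
e^{\varepsilon_j\min(\diam X,\,r_j|X|)+\lambda|X|}\le C(\lambda)
\quad(\lambda\ge0),\label{s1}\\
\varepsilon_jr_j\ge4T\,C(\lambda_{j-1}),\qquad
\sum_{j=1}^J\varepsilon_j\ge2T\,C(0).\label{s2}
\end{gather}
Under (E1), take $\varepsilon_j=a/2$. Then (\ref{s1}) holds with a function
$C$ that does not depend on the $r_j$. Choose the $r_j$ one after another, and
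then choose $J$, to obtain (\ref{s2}).

Under (E2), take $i_j=i_0+2j$, $r_j=\tow(i_j)$ and $\varepsilon_j=a/(4ki_j)$.
For all $D\ge0$ we have $\min(D,r_j)/i_j\le2D/\log^*D$. This is clear for
$D\le r_j$, and for $D>r_j$ it holds because $\tow(i)/i$ is nondecreasing.
Hence $\varepsilon_j\min(D,kr_j)\le aD/(2\log^*D)$, and (\ref{s1}) holds with
$C(\lambda)=C(0)e^{k\lambda}$, where $C(0)$ does not depend on $i_0$. With
$r_0:=\tow(i_0)$ we have
\[
C(\lambda_{j-1})\le C(0)e^{ar_{j-1}},\qquad
\varepsilon_jr_j\ge\frac{a}{4k(r_{j-1}+2)}\,2^{2^{r_{j-1}}}.
\]
So the first inequality in (\ref{s2}) holds for all $j$ if $i_0$ is large.
The second holds for large $J$, since $\sum_j\varepsilon_j$ diverges.

Next, let $|S|_r:=|S+\{0,\dots,r-1\}|$ and
$F(S):=\sum_{j}\varepsilon_j|S|_{r_j}$. We claim that
\begin{equation}\label{super}
\sum_{X\cap S\ne\emptyset}\phi(X)\,e^{F(S\cup X)-F(S)}\le\frac{F(S)}{T}.
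\end{equation}
If $X$ meets $S$, then
\[
0\le\delta_j:=|S\cup X|_{r_j}-|S|_{r_j}\le|X|_{r_j}-r_j\le\min(\diam X,r_j|X|).
\]
Cut $S$ into groups at the gaps longer than $r_j$. There are at most
$|S|_{r_j}/r_j$ groups. If $\delta_j>0$, the convex hull of $X$ contains the
first or the last point of some group. Indeed, otherwise $X$ would lie between
the two ends of one group, and $\delta_j$ would vanish. A given point lies in
the hull of $1+\diam X$ translates of $X$. Therefore the sets $X$ for which
$j$ is the largest index with $\delta_j>0$ contribute to (\ref{super}) at most
\[
\frac{2|S|_{r_j}}{r_j}\,C(\lambda_{j-1})\le\frac{\varepsilon_j|S|_{r_j}}{2T}.
\]
The sets with all $\delta_j=0$ contribute at most $|S|\,C(0)\le F(S)/(2T)$.
Adding these bounds gives (\ref{super}).

Finally, define $G^{0}_t(S):=1$ and
\[
G^{m+1}_t(S):=1+\int_0^t\sum_{X\cap S\ne\emptyset}\phi(X)\,G^{m}_s(S\cup X)\,ds .
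\]
By (\ref{super}) and induction, $G^m_t(S)\le e^{tF(S)/T}$ for $0\le t\le T$.
On the other hand, $G^m_t(S)$ is the sum of
$\frac{t^l}{l!}\phi(X_1)\cdots\phi(X_l)$ over $l\le m$ and over the sequences
in which each $X_i$ meets $S\cup X_1\cup\dots\cup X_{i-1}$. Only such
sequences contribute to the commutator series of $e^{zH}Qe^{-zH}$. Its norm is
thus at most $e^{F(S)}\|Q\|$, and $F(S)\le\lambda_J|S|$.
\epf

\begin{cor}\label{cut}
Let $\Phi$ be admissible, $T>0$ and $b\in\N$. There is a constant $c$ with the
following property. Let $H=H_\Phi(I)$ for a finite interval $I$, let $B$ be a
set of at most $b$ sites, and let $H_0$ be obtained from $H$ by deleting some
terms $\Phi(X)$ for which the hull of $X$ meets $B$. Then, for $|\alpha|\le T$,
the operator $E:=e^{\alpha H/2}e^{-\alpha H_0/2}$ satisfies
\[
\|E\|,\ \|E^{-1}\|,\ \|HE-EH_0\|\le c,\qquad
c^{-2}e^{\alpha H_0}\le e^{\alpha H}\le c^2e^{\alpha H_0}.
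\]
\end{cor}
\pf
By Theorem \ref{entire}, $W(t):=e^{tH_0}(H-H_0)e^{-tH_0}$ has norm at most
$b\|\Phi\|_\lambda$ for $|t|\le T$. For $E(t):=e^{tH}e^{-tH_0}$ we have
$E'=HE-EH_0=EW$ and $(E^{-1})'=-WE^{-1}$. Gronwall's inequality gives the
norm bounds. The operator inequalities follow from
$e^{\alpha H}=e^{\alpha H_0/2}E^*Ee^{\alpha H_0/2}$.
\epf

\section{Large deviation principle for KMS-states}\label{kms}
For positive numbers, operators or functionals, $x\asymp y$ means that
$c^{-1}y\le x\le cy$. Here $c$ is independent of the intervals involved, and
is uniform for $\alpha$ in compact sets.

We say that a state $\omega$ {\it factorizes} if there are $p\in\N$ and a
multiple $l\ge0$ of $p$ such that $\omega\circ\gamma_p=\omega$ and
\begin{equation}\label{fact}
\omega|_{\al_{I\cup I'}}\asymp\omega|_{\al_I}\otimes\omega|_{\al_{I'}},
\qquad I=[1,n],\quad I'=[n+l+1,n+l+m],
\end{equation}
for all $n,m\in p\N$.
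\begin{prop}\label{diff}
If $\omega$ factorizes and $\Phi$ is admissible, then $f$ exists and is
differentiable on $\R$.
\end{prop}
\pf
Corollary \ref{cut} gives $Z_{n+1}\asymp Z_n$. Together with (\ref{fact}), it
also gives $Z_{n+m}\asymp Z_{n+l+m}\asymp Z_nZ_m$ for $n,m\in p\N$. By Fekete's
lemma, applied in both directions, $f$ exists and
\begin{equation}\label{sharp}
Z_n(\alpha)\asymp e^{nf(\alpha)}.
\end{equation}

The function $f$ is convex. Fix $\alpha$, and let $x_-\le x_+$ be the one-sided
derivatives of $f$ at $\alpha$. Consider the probability measures
$\sigma_n(dx):=Z_n(\alpha)^{-1}e^{n\alpha x}\mu_n(dx)$. We have
$\int e^{ux}d\sigma_n=Z_n(\alpha+u/n)/Z_n(\alpha)$. By (\ref{sharp}), there is
$c_0>0$ such that every weak limit point $\sigma$ of $\{\sigma_n\}$ satisfies
\[
c_0\le\int e^{\pm u(x-x_\pm)}\,\sigma(dx)\le c_0^{-1},\qquad u>0 .
\]
Letting $u\to\infty$, we see that every limit point has an atom of mass at
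least $c_0$ at $x_-$ and at $x_+$.

Let $\sigma_n\to\sigma$ along a subsequence of $p\N$, and fix $0<t<1$. Write
$n=n'+l+n''$ with $n',n''\in p\N$ and $n'/n\to t$. Passing to a further
subsequence, we may assume $\sigma_{n'}\to\sigma'$ and
$\sigma_{n''}\to\sigma''$. Apply Corollary \ref{cut} to
\[
H=H_\Phi([1,n]),\qquad H_0=H_\Phi([1,n'])+H_\Phi([n'+l+1,n]).
\]
Since $HE-EH_0$ is bounded, $\|g(H/n)E-Eg(H_0/n)\|\to0$ for every polynomial
$g$, and hence for every continuous real function $g$. With
$\|Q\|_\omega:=\omega(Q^*Q)^{1/2}$, this gives
\[
\|g(H/n)e^{\alpha H/2}\|_\omega
\ge c^{-1}\|g(H_0/n)e^{\alpha H_0/2}\|_\omega-o(1)\|e^{\alpha H_0/2}\|_\omega .
\]
The square of the left side is $Z_n\int g^2d\sigma_n$. By (\ref{fact}),
$\|e^{\alpha H_0/2}\|_\omega^2\asymp Z_{n'}Z_{n''}\asymp Z_n$ and
\[
\|g(H_0/n)e^{\alpha H_0/2}\|_\omega^2\asymp
Z_n\iint g\Big(\frac{n'x+n''y}{n}\Big)^2\sigma_{n'}(dx)\,\sigma_{n''}(dy).
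\]
In the limit we obtain, with $c_1>0$ independent of $g$ and $t$,
\[
\int g^2d\sigma\ge c_1\iint g(tx+(1-t)y)^2\,\sigma'(dx)\,\sigma''(dy)
\ge c_1c_0^2\,g(tx_-+(1-t)x_+)^2 .
\]
So $\sigma$ has an atom of mass at least $c_1c_0^2$ at every point between
$x_-$ and $x_+$. This forces $x_-=x_+$.
\epf

\noindent{\it Proof of Theorem \ref{tkms}}\quad
Let $\omega_n$ be the local Gibbs state of $H_\Psi([1,n])$. For $N>n$,
Corollary \ref{cut} gives
\[
e^{-\beta H_\Psi([-N,N])}\asymp e^{-\beta H_\Psi([-N,0])}\otimes
e^{-\beta H_\Psi([1,n])}\otimes e^{-\beta H_\Psi([n+1,N])}.
\]
Normalizing and letting $N\to\infty$, we get
$\omega|_{\al_{[1,n]}}\asymp\omega_n$. The same corollary gives
$\omega_{n+m}\asymp\omega_n\otimes\omega_m$. Hence $\omega$ factorizes with
$p=1$ and $l=0$. Now apply Proposition \ref{diff} and Theorem \ref{ge}.
\epf

\section{Large deviation principle for $C^*$-finitely correlated states}
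\label{finite}
We use the following decomposition from \cite{fnw}, as in
\cite[Lemma 4.1]{og}. A $C^*$-finitely correlated state is a finite convex
combination of periodic states. After the sites are grouped in blocks of a
suitable length $p$, each of these is generated by a triple for which
$\hat{\cal E}^j$ converges to the map $\Pi(b):=\rho(b)1$.

\medskip
\noindent{\it Proof of Theorem \ref{tfc}}\quad
Consider one such component. Since $\rho$ is faithful, the Choi matrices of
$\Pi$ between the simple summands of $\cal B$ are strictly positive. So for
some $j$ both $\hat{\cal E}^j-\frac12\Pi$ and $2\Pi-\hat{\cal E}^j$ are
completely positive. In (\ref{fcs}), a gap of $j$ blocks inserts the map
$\hat{\cal E}^j$, and replacing this map by $\Pi$ gives the product of the two
marginals. Thus the component factorizes, with $l=jp$. By Proposition
\ref{diff} and Theorem \ref{ge}, it satisfies the principle with a good rate
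function. The convex combination satisfies the principle with the minimum of
these finitely many rate functions.
\epf

\section{Constrained dynamics on a directed graph}\label{graphs}
Consider a finite directed graph without loops, with vertex set $V$. Each edge
leads from a {\it parent} to a {\it child}. Some vertices are declared
{\it mobile}, and these have weights $c_v\in(0,1]$. Every vertex has a state in
$\{0,1,2\}$. A mobile vertex $v$ may move only when all its children are in
state $1$, and then its allowed moves are
\begin{align*}
0\leftrightarrow1&\quad\text{if all parents of $v$ are in state $0$},\\
1\leftrightarrow2&\quad\text{if all parents of $v$ are in state $2$}.
\end{align*}
Let $M_v$ be the symmetric matrix indexed by $\{0,1,2\}^V$ whose entries are
$1$ for the allowed moves of $v$ and $0$ otherwise. Then $\|M_v\|\le2$. Given
$K>0$ and a subset $V_*\subset V$, put
\begin{equation}\label{defA}
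A:=\sum_{v\text{ mobile}}c_vM_v+K\,\#\{v\in V_*:s_v=2\}.
\end{equation}
The {\it grounded} vertices form the smallest set with the following property:
a mobile vertex all of whose parents are grounded is itself grounded. If every
vertex is grounded, the graph is acyclic. In that case the {\it height} $h(v)$
is the largest number of vertices on a directed path starting at $v$.

\begin{lem}\label{graph}
{\bf (i)} For every $s\in\{0,1,2\}^V$,
\[
\log\me{s}{e^A}{s}\le2|V|+K\,\#\{v\in V_*: s_v\ne0\text{ or $v$ is grounded}\}.
\]
{\bf (ii)} If every vertex is grounded, the constant configuration $\bf0$
satisfies
\[
\log\me{\bf0}{e^A}{\bf0}\ge\frac K2|V_*|
-4\sum_{v\in V}\log\frac{8h(v)(h(v)+1)}{c_v}.
\]
\end{lem}
\pf
(i) Follow any sequence of allowed moves starting from $s$. We claim that a
vertex $v$ which starts in state $0$ and reaches state $2$ is grounded. We use
induction on the time at which $v$ first reaches $2$. Certainly $v$ is mobile.
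Let $u$ be a parent of $v$. Until the first move of $v$, the vertex $u$ has a
child in state $0$ and cannot move. The first move of $v$ requires $u$ to be
in state $0$. So $s_u=0$. When $v$ first moves to $2$, the vertex $u$ is
already in state $2$. By induction $u$ is grounded, and the claim follows.

The configurations reachable from $s$ span a subspace invariant under $A$.
By the claim, the norm of $A$ on this subspace is at most the right side of
(i).

(ii) All entries of $A$ are nonnegative, and vertices of equal height are
never adjacent. To pass from $\bf0$ to $\bf1$, move the vertices of height
$1$, then those of height $2$, and so on. The $m$ vertices of a given height
may be moved in any order, and these $m!$ orders cancel the factor $1/m!$ in
the exponential series. Allot the time $1/(8j(j+1))$ to height $j$. These
times add up to less than $1/8$, and the diagonal entries of $e^{tA}$ are at
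least $1$ for $t\ge0$. Therefore
\[
\me{\bf1}{e^{A/8}}{\bf0}\ge\prod_{v}\frac{c_v}{8h(v)(h(v)+1)} .
\]
Taking the heights in decreasing order gives the same bound for
$\me{\bf2}{e^{A/8}}{\bf1}$. We conclude from
\[
\me{\bf0}{e^A}{\bf0}\ge\me{\bf1}{e^{A/8}}{\bf0}^2\,
\me{\bf2}{e^{A/8}}{\bf1}^2\,\me{\bf2}{e^{A/2}}{\bf2}
\]
and $\me{\bf2}{e^{A/2}}{\bf2}\ge e^{K|V_*|/2}$.
\epf

In the plane we need a tree whose heights are small on average. The following
lemma is proved in Appendix \ref{apptree}.
\begin{lem}\label{tree}
For each $m$, the triangle $\Delta_m:=\{x\in[1,m]^2:x_1+x_2\le m+1\}$ carries
a tree with root $(m,1)$, in which the parent of every other vertex $x$ is
$x+(1,0)$ or $x+(1,-1)$, such that
\[
\sum_{v\in\Delta_m}\log\big(8h(v)(h(v)+1)\big)\le C_0m^2 .
\]
Here $C_0$ is an absolute constant.
\end{lem}
Suppose that a graph consists of this tree and of $o(m^2/\log m)$ ancestors of
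its root. Suppose also that all vertices are grounded and have weight $1$, and
that $V_*=\Delta_m$. The additional vertices have height $O(m^2)$, so Lemma
\ref{graph}(ii) gives
\begin{equation}\label{gain}
\log\me{\bf0}{e^A}{\bf0}\ge\big(K/4-4C_0-o(1)\big)m^2 .
\end{equation}
We encode the tree by three {\it tree labels} $\rightarrow$, $\searrow$ and
$\downarrow$. They name as parent the neighbour in the direction $(1,0)$,
$(1,-1)$ and $(0,-1)$, respectively. A vertex labelled $\rightarrow$ or
$\searrow$ is mobile exactly when that neighbour carries a tree label. The
label $\downarrow$ is used for the root, and its mobility will be specified in
each model. In the next two sections all weights are $1$, and $V_*$ is the set
of vertices with a tree label.

\section{Failure for product states}\label{prod}
In this section we prove Theorem \ref{tprod}. It suffices to take $\nu=2$.
Let $|0\rangle,\dots,|d-1\rangle$ be an eigenbasis of the one-site density
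matrix, numbered so that the first two eigenvalues satisfy $p_0>p_1>0$. Then
$\omega(Q)={\mathbb E}\me{\xi}{Q}{\xi}$ for local $Q$, where $\xi$ is a
configuration of independent letters.

Fix a large integer $R$, and put $r:=\lfloor R^2/3\rfloor$. Call a word of
length $r$ {\it high} if the number of its $0$'s exceeds the number of its
$1$'s by at least $(p_0-p_1)r/2$. Call it {\it low} if exchanging the letters
$0$ and $1$ makes it high. For large $R$,
\[
{\mathbb P}(\text{high})\ge\tfrac12,\qquad
{\mathbb P}(\text{low})\le e^{-\eta r},\qquad
\eta:=\tfrac12(p_0-p_1)\log(p_0/p_1).
\]
The first bound is the law of large numbers. The second follows by comparing
the probability of a low word with that of the exchanged word. We set
$K:=\eta r/2$.

An $R\times R$ square $B$ is {\it framed} in $\xi$ if its outer ring of sites
carries only $1$'s and its second ring carries only $0$'s. Let $B^\circ$ be
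$B$ without its outer ring. For distinct framed squares we have
\begin{equation}\label{disj}
B^\circ\cap B'=\emptyset .
\end{equation}
Indeed, the outer ring of $B'$ is connected and does not fit into $B^\circ$.
If it met $B^\circ$, it would meet the second ring of $B$, which is impossible.
So the connected set $B^\circ$ lies either outside $B'$ or inside
$(B')^\circ$, and the latter would give $B=B'$.

Inside the second ring we fix three label sites and two {\it registers} of $r$
sites each, all disjoint. Four patterns of $0$'s and $1$'s on the label sites
stand for the three tree labels and for a fourth label, {\it wire}. A
{\it cell} is a framed square in $\Lambda$ which has one of these labels, and
whose registers are (high, high), (low, high) or (low, low). These three
possibilities are the states $0$, $1$ and $2$ of the cell. A move
$0\leftrightarrow1$ exchanges the letters $0$ and $1$ in the first register,
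and a move $1\leftrightarrow2$ does so in the second. By (\ref{disj}), applied
before and after the move, a move does not create, destroy or alter any other
cell.

The cells are the vertices of a graph, with the directions of Section
\ref{graphs} scaled by $R$. A wire cell names as parent the square displaced
by $(-R,0)$. There is an edge whenever the square named by a cell is a cell.
We say that $B$ touches the left (right) side if the site immediately to the
left (right) of its bottom row is not in $\Lambda$. The remaining mobility
rules are as follows.
\begin{itemize}
\item A wire cell is mobile if and only if it touches the left side or its
parent is a wire cell.
\item A cell labelled $\downarrow$ is mobile if and only if it touches the
right side and its parent is a wire cell.
\end{itemize}
The Hilbert space of $\Lambda$ is a direct sum of subspaces, each spanned by
the configurations obtained from one another by changing the states of cells.
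Let $A_\Lambda$ act on each of these subspaces as the operator (\ref{defA}).

\begin{lem}
There is a finite range interaction $\Phi$ such that
$H_\Phi(\Lambda)=A_\Lambda$ for every finite $\Lambda$.
\end{lem}
\pf
Let $U_B$ be the $3R\times3R$ square concentric with $B$. By construction,
$A_\Lambda=\sum_Ba_B(\Lambda\cap U_B)$. Here $a_B(Y)\in\al_Y$ is self-adjoint,
depends on $(B,Y)$ in a translation covariant way, and vanishes unless
$B\subset Y$. By M\"obius inversion, the interaction
\[
\Phi(X):=\sum_{B:\,X\subset U_B}\ \sum_{Y\subset X}(-1)^{|X\setminus Y|}a_B(Y)
\]
has the required property.
\epf

\noindent{\it Proof of Theorem \ref{tprod}}\quad
Suppose that $\Lambda_n$ contains a grounded tree cell. Following parents, we
reach a cell labelled $\downarrow$ that touches the right side. Below it
begins a row of wire cells that ends at the left side. Hence $R$ divides $n$.

If $R$ does not divide $n$, Lemma \ref{graph}(i) and (\ref{disj}) therefore give
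\[
Z_n(1)\le e^{2n^2/(R-2)^2}\,{\mathbb E}\,e^{KN},
\]
where $N$ is the number of cells with a low first register. By (\ref{disj}),
any $j$ given squares are all cells of this kind with probability at most
$e^{-\eta rj}$. Summing over sets of squares, we get
${\mathbb E}\,e^{KN}\le(1+e^{K-\eta r})^{n^2}$. Thus
\begin{equation}\label{up1}
\limsup_{n\to\infty,\ R\nmid n}n^{-2}\log Z_n(1)\le\frac2{(R-2)^2}+e^{-\eta r/2}.
\end{equation}

Now let $n=R(m+1)$, and divide $\Lambda_n$ into $(m+1)^2$ squares. Consider
the following event. All these squares are framed and have high registers.
The bottom row consists of wire cells. Above it lies the tree of Lemma
\ref{tree}, with its root in the last column. The remaining squares have a
fixed pattern on their label sites that is not a label. This event has
probability at least $(p_1^{8R+3}/4)^{(m+1)^2}$. On it there are no further
cells, by (\ref{disj}), and all cells are grounded and in state $0$. By
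(\ref{gain}),
\begin{equation}\label{low1}
\liminf_{n\to\infty,\ R\mid n}n^{-2}\log Z_n(1)\ge
\frac{K/4-4C_0+\log(p_1^{8R+3}/4)}{R^2}.
\end{equation}
As $R\to\infty$, the right side of (\ref{up1}) tends to $0$ and that of
(\ref{low1}) tends to $\eta/24$. So for large $R$ the limit $f(1)$ does not
exist, and Theorem \ref{ge} applies.
\epf

\section{Failure for a one-site observable}\label{one}
In this section we prove Theorem \ref{tone}. The interaction $\Psi$ cannot
detect the boundary of $\Lambda_n$, so divisibility is of no use. Instead, we
require each tree to be attached to a long thin structure which exists only at
very sparse scales. These structures cannot cross, so small trees cannot fill
a large box.

A {\it labelling} $\zeta$ assigns labels to a finite set of $|\zeta|$ sites of
$\Z^2$ and leaves the other sites blank. Each label names some of the eight
neighbours of its site as parents. This defines a graph on the labelled sites.
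Let $U_x$ be the $3\times3$ square centred at $x$. The next lemma is proved in
Appendix \ref{applab}.
\begin{lem}\label{labels}
There are a finite set $\cal L$ of labels, containing the tree labels, and a
translation invariant rule deciding from the labels in $U_x$ whether $x$ is
mobile, with the following properties. Let $g_n(\zeta)$ be the number of
grounded tree sites in $\Lambda_n$, and let $k\in\{32,32^2,32^3,\dots\}$.
\begin{description}
\item[(i)] If $n=4^k$ and $|\zeta|<n^3$, then $g_n(\zeta)\le n^2/8$.
\item[(ii)] If $n=3^k$, there is a labelling in which every site is grounded,
and which consists of the tree of Lemma \ref{tree} on $\Delta_n$ and of
$O(k4^k)$ ancestors of its root. These ancestors are not tree sites.
\end{description}
\end{lem}

The one-site Hilbert space has as a basis one blank vector and the
$D:=3|{\cal L}|$ pairs (label, state). Put $z:=1/(128D)$, and define $b$ by
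$e^{36-b}=z$. Let $\Psi(\{x\})$ be diagonal, with value $0$ on the blank
vector, $b$ on a tree label in state $2$, and $K+b$ on every other basis
vector. Let $\Psi(U_x):=-M_x$, where $M_x\in\al_{U_x}$ performs the allowed
moves at $x$, and vanishes when $x$ is blank or not mobile. All other terms
are zero. The labels are conserved, and on the configurations with labelling
$\zeta$ the Hamiltonian is $(K+b)|\zeta|-A_\zeta$, with $A_\zeta$ as in
(\ref{defA}). Let $P$ be the projection onto the tree labels in state $0$.

Let $\omega$ be any $(\tau_\Psi,1)$-KMS state. On diagonal operators it defines
a probability measure on configurations. Let $q(B)$ be the probability that
the finite set $B$ is blank. A {\it cluster} is a connected component of the
set of labelled sites, for the eight-neighbour adjacency. Let $\Gamma(B)$ be
the set of labellings all of whose clusters meet $B$. For $\zeta\in\Gamma(B)$,
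let $\bar\zeta$ be the union of $B$ and of the squares $U_x$ over the labelled
sites $x$. At most $64^j$ connected sets of $j$ sites contain a given site.
Hence, summing also over the states $s$ of the labelled sites,
\begin{equation}\label{animals}
\sum_{\zeta\in\Gamma(B)}\sum_sz^{|\zeta|}
\le\Big(1+\sum_{j\ge1}(64Dz)^j\Big)^{|B|}=2^{|B|}.
\end{equation}

\begin{lem}\label{state}
Almost surely all clusters are finite. The probability that the clusters
meeting $B$ form the labelling $\zeta\in\Gamma(B)$, with states $s$, is
\begin{equation}\label{prob}
q(\bar\zeta)\,e^{-(K+b)|\zeta|}\me{s}{e^{A_\zeta}}{s}.
\end{equation}
Moreover, $q(B)\ge2^{-|B|}$.
\end{lem}
\pf
For local $X$, write $[H,X]$ for the commutator with $H_\Psi(\Lambda)$, where
$\Lambda$ is large. The KMS condition implies the energy--entropy inequality
\cite[Theorem 5.3.15]{br}
\[
\omega(X^*[H,X])\ge\omega(X^*X)\log\frac{\omega(X^*X)}{\omega(XX^*)} .
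\]
Fix a finite set $S$, and let $P_S$ project onto the configurations with no
blank site in $S$. Apply the inequality to $X=|\text{blank}\rangle\langle\xi|$
on $S$, and sum over the $D^{|S|}$ basis vectors $\xi$ without a blank site.
On the left, the one-site terms contribute at most $-b|S|\omega(P_S)$. The
terms $M_x$ that meet $S$ have total norm at most $18|S|$ and commute with
$P_S$, so they contribute at most $36|S|\omega(P_S)$. The right side is at
least $\omega(P_S)\log(\omega(P_S)D^{-|S|})$, by $\omega(XX^*)\le1$ and
convexity. Hence $\omega(P_S)\le(Dz)^{|S|}=128^{-|S|}$. There are at most
$8^j$ paths of $j$ sites from a given site, so all clusters are finite almost
surely.

The event in the lemma is $X_sX_s^*$, where
$X_s:=|\zeta,s\rangle\langle\text{blank}|$ on $\bar\zeta$. If $x\in\bar\zeta$
is blank in $\zeta$, then $M_xX_s=X_sM_x=0$. If $x\notin\bar\zeta$, then $U_x$
contains no labelled site of $\zeta$, and $M_x$ commutes with $X_s$. It
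follows that
\[
[H,X_s]=\sum_{s'}\me{s'}{(K+b)|\zeta|-A_\zeta}{s}\,X_{s'} .
\]
Thus $X_s$ is entire analytic. Also
$\omega(X_s^*X_{s'})=\delta_{ss'}q(\bar\zeta)$. So the KMS condition
$\omega(X_sX_s^*)=\omega(X_s^*\tau_\Psi^i(X_s))$ gives (\ref{prob}).

Finally, (\ref{prob}) is at most $q(B)e^{(2-b)|\zeta|}\le q(B)z^{|\zeta|}$.
These probabilities add up to $1$, so (\ref{animals}) gives
$q(B)\ge2^{-|B|}$.
\epf

\noindent{\it Proof of Theorem \ref{tone}}\quad
Take $\alpha=K+b$. Let $N=N(\zeta,s)\le n^2$ be the number of tree sites of
$\Lambda_n$ in state $0$. By Lemma \ref{state},
\begin{equation}\label{sum}
Z_n(\alpha)=\sum_{\zeta\in\Gamma(\Lambda_n)}\sum_s
q(\bar\zeta)\,e^{-(K+b)(|\zeta|-N)}\me{s}{e^{A_\zeta}}{s}.
\end{equation}
Lemma \ref{graph}(i) gives
$\log\me{s}{e^{A_\zeta}}{s}\le2|\zeta|+K(|\zeta|-N)+Kg_n(\zeta)$. Since
$e^{2-b}\le z/2$, each term of (\ref{sum}) is at most
\[
z^{|\zeta|}\,e^{bn^2}\,2^{-|\zeta|}e^{Kg_n(\zeta)} .
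\]
Let $n=4^k$, where $k$ is a large power of $32$. Then
$2^{-|\zeta|}e^{Kg_n(\zeta)}\le e^{Kn^2/8}$. For $|\zeta|<n^3$ this follows
from Lemma \ref{labels}(i), and otherwise from $g_n\le n^2$. By
(\ref{animals}),
\[
n^{-2}\log Z_n(\alpha)\le K/8+b+\log2 .
\]

Now let $n=3^k$. In (\ref{sum}), keep only the labelling of Lemma
\ref{labels}(ii), with $s=\bf0$. Here $|\zeta|-N=O(k4^k)=o(n^2/\log n)$ and
$|\bar\zeta|=n^2+o(n^2)$. By Lemma \ref{state} and (\ref{gain}),
\[
n^{-2}\log Z_n(\alpha)\ge K/4-4C_0-\log2-o(1).
\]
The constants $b$ and $C_0$ do not depend on $K$ or on $\omega$. If $K$ is
large, $f(K+b)$ exists in no KMS-state, and Theorem \ref{ge} applies.
\epf

\section{Sharpness of the decay condition}\label{opt}
We return to $\nu=1$ and prove Theorem \ref{topt}. An interaction of infinite
range can contain terms that depend on the length of the interval. Let $W_I$
be a translation covariant family of self-adjoint operators, indexed by the
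intervals $I=[x,y]$. Suppose that $W_I\in\al_{Y}$, where
$\{x,y\}\subset Y\subset I$. Add $W_I$ to the interaction on the sets $Y$ and
$Y\cup\{x-1,y+1\}$, and add $-W_I$ on the sets $Y\cup\{x-1\}$ and
$Y\cup\{y+1\}$. In the sum over the subsets of $[1,n]$ these contributions
cancel unless $I=[1,n]$. Their only effect is therefore to add $W_{[1,n]}$ to
$H_\Phi([1,n])$.

\medskip
\noindent{\it Proof of Theorem \ref{topt}(i)}\quad
Take $d=2$, the product state with one-site weights proportional to
$(1,e^{-K})$, and the one-site term $K|1\rangle\langle1|$. Put
$\kappa=2\lambda_0+1$. For even $n$, add
\[
W_{[1,n]}:=e^{-\kappa n}\big(|0\cdots0\rangle\langle1\cdots1|
+|1\cdots1\rangle\langle0\cdots0|\big).
\]
The resulting interaction is in class (i). For odd $n$ we have $Z_n(1)\le2^n$.
For even $n$, write $H=H_\Phi([1,n])$. Its entries are nonnegative, so
\[
Z_n(1)\ge2^{-n}\me{\bf1}{e^{H/4}}{\bf0}^2\me{\bf1}{e^{H/2}}{\bf1}
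\ge2^{-n-4}e^{-2\kappa n+Kn/2}.
\]
For large $K$, the limit $f(1)$ does not exist.
\epf

\noindent{\it Proof of Theorem \ref{topt}(ii)}\quad
We use two letters $\#$ and $*$ without a state, and two letters $\sf F$ and
$\sf P$, called {\it ports}, with a state in $\{0,1,2\}$. Thus $d=8$. A
{\it tag} of level $i\ge0$ consists of $\#$, then $i$ letters $*$, then a
port. Denote the two tags of level $i$ by $t_i^{\sf F}$ and $t_i^{\sf P}$.
Put $k_0=1$, and define words $u_i$ of length $\ell_i$ by
\[
u_0:=t_0^{\sf F},\qquad
u_i:=t_i^{\sf F}u_{i-1}\,(t_i^{\sf P}u_{i-1})^{k_i-1},\qquad
\ell_i=k_i(\ell_{i-1}+i+2).
\]
Here $k_i\ge2$ is chosen so large that $w(3\ell_i)\le2^{-i}\ell_i$. Let
\[
c_i:=\exp\big(-w(3\ell_i)-ik_i(i+2)\big).
\]

A {\it family} of level $i$ is a sequence of $k_i$ tags of level $i$, spaced as
in $u_i$, of which the first has the port $\sf F$ and the others have the port
$\sf P$. Distinct families have no port in common. Given a configuration on
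$[1,n]$, we define a graph. Its vertices are the families whose ports are all
in the same state, together with each of the remaining ports. Whenever a tag
of level $i+1$ is immediately followed by a tag $t_i^{\sf F}$, there is an
edge from the vertex containing the first port to the vertex containing the
second. A family vertex of level $i$ is mobile, with weight $c_i$, if it has a
parent and, in case $i\ge1$, each of its ports is followed by a tag
$t_{i-1}^{\sf F}$. If $n=\ell_i$, we drop the requirement of a parent for a
family of level $i$ that starts at the site $1$. No other vertex is mobile. A
move changes all the ports of a family together, so it preserves the graph.
Let $V_*$ consist of the families of level $0$.

The resulting operator (\ref{defA}) equals $H_\Phi([1,n])$ for a translation
invariant $\Phi$, where the exceptional move for $n=\ell_i$ is realized as
$W_{[1,n]}$. A move of level $i$ involves only the tags of the family, the
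preceding tag and the following tags. So for each $i$ there are at most five
such terms up to translation. Each has norm at most $2c_i$, and sits on a set
of at most $3k_i(i+2)$ sites and of diameter at most $3\ell_i$. By the choice
of $c_i$, the interaction $\Phi$ is in class (ii).

Let $\omega$ be the product state whose one-site weights are proportional to
$e^{-K}$ for the ports in state $1$ or $2$, and to $1$ for the four other
basis vectors. If $n$ is not one of the $\ell_i$, every mobile vertex has a
parent, so no vertex is grounded. Lemma \ref{graph}(i) then gives
$Z_n(1)\le(2e^2)^n$.

If $n=\ell_i$, the word $u_i$ with all ports in state $0$ has probability at
least $8^{-n}$, and all its vertices are grounded. It has at most $n/\ell_j$
vertices of level $j$, and they have height $j+1$. Also $|V_*|\ge\theta n$,
where
\[
\theta:=\frac12\prod_{j\ge1}\frac{\ell_{j-1}}{\ell_{j-1}+j+2}>0 .
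\]
By Lemma \ref{graph}(ii),
\[
n^{-1}\log Z_n(1)\ge\frac{\theta K}2-\log8
-4\sum_{j\ge0}\frac1{\ell_j}\log\frac{8(j+1)(j+2)}{c_j}.
\]
The series converges, because $w(3\ell_j)/\ell_j\le2^{-j}$ and
$k_j/\ell_j\le1/\ell_{j-1}\le2^{-j}$ for $j\ge1$. Neither the series nor
$\theta$ depends on $K$. So for large $K$ the limit $f(1)$ does not exist.
\epf

\appendix
\section{A tree with small heights}\label{apptree}
We prove Lemma \ref{tree}. Write the points of $\Delta_m$ as $(m-i-j,1+j)$,
where $i,j\ge0$ and $i+j<m$. Let $\val$ be the $2$-adic valuation, with
$\val(0)=\infty$. In the coordinates $(i,j)$, let the parent of
$(i,j)\ne(0,0)$ be $(i-1,j)$ if $\val(i)\le\val(j)$, and $(i,j-1)$ otherwise.
This gives a tree with the required root and edge directions.

A parent shares with its child the coordinate in which the child has the
larger valuation. So $k(i,j):=\max(\val(i),\val(j))$ does not increase along a
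directed path. On a path starting at a vertex with $k(i,j)=k<\infty$, neither
coordinate is ever a multiple of $2^{k+1}$, and each step increases one
coordinate by $1$. The height of such a vertex is therefore at most $2^{k+2}$.
There are at most $2^{1-k}m^2$ such vertices. The vertices with $k=\infty$
number at most $2m$, and have height at most $m$. Thus
\[
\sum_v\log h(v)\le m^2\sum_{k\ge0}2^{1-k}(k+2)\log2+2m\log m=O(m^2),
\]
which proves the lemma.
\epf

\section{Construction of the labels}\label{applab}
We prove Lemma \ref{labels}. Besides the tree labels we use {\it block labels}.
A block label has one of four kinds: $\sf A$ (arm), $\sf J$ (junction),
$\sf U$ (up) or $\sf D$ (down). It carries a digit, a carry bit, a diagonal
bit, and a subset of the flags left, right, top and bottom. The flags say on
which sides of its block the site claims to lie.

A block site has the following {\it internal} parents. Its left neighbour is
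one, unless the site is flagged left. For the kinds $\sf A$, $\sf J$ and
$\sf D$, its lower neighbour is one, unless the site is flagged bottom. For
the kind $\sf U$, its upper neighbour is one, unless the site is flagged top.
There are also three {\it external} parents:
\begin{itemize}
\item the left neighbour of an $\sf A$-site flagged left, which must have kind
$\sf J$;
\item the upper neighbour of a $\sf J$-site flagged top, which must have kind
$\sf U$;
\item the lower neighbour of a $\sf J$-site flagged bottom, which must have
kind $\sf D$.
\end{itemize}
A block site is mobile when the following conditions hold there.
\begin{description}
\item[(a)] Each internal parent has the same kind as the site, and is not
flagged with the side facing the site. Each external parent has the prescribed
kind, and is flagged with the side facing the site.
\item[(b)] A left parent has the same top and bottom flags as the site. An
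upper or lower parent has the same left and right flags as the site.
\item[(c)] The counting rules below are obeyed.
\end{description}
A {\it head} is a site of kind $\sf A$, $\sf J$ or $\sf D$ flagged right and
top, or a site of kind $\sf U$ flagged right and bottom. Suppose that a head
is grounded. Following internal parents horizontally and vertically, we reach
flagged sides after finitely many steps. By (a), (b) and induction on the
distance from the head, the head and its internal ancestors fill a rectangle
in which all flags are correct. We call this rectangle a block.

We read the digits in each column of an $\sf A$- or $\sf J$-block, and in each
row of a $\sf U$- or $\sf D$-block, as an integer. The base is $3$ for $\sf A$,
$32$ for $\sf J$, and $4$ for $\sf U$ and $\sf D$. Adding $1$ to an integer is
described by relations between neighbouring digits and carry bits. Conditions
on $3\times3$ squares can therefore force these lines to read $0,1,2,\dots$,
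starting from the line through the head and without overflow. We impose these
conditions, together with the following ones.
\begin{itemize}
\item In the kinds $\sf A$, $\sf U$ and $\sf D$, all digits of the last line
are maximal. So an $\sf A$-block with $k$ rows has $3^k$ columns, and a
$\sf U$- or $\sf D$-block with $k$ columns has $4^k$ rows.
\item In the kind $\sf J$, the last column, read from the least significant
digit, is a nonempty string of $31$'s followed by $0$'s. So the number of
columns is $32^j$ for some $j\ge1$.
\item In the kind $\sf J$, the diagonal bit is set at the head, and is passed
from each site to its lower left neighbour in the block. It may be set on the
left or bottom side only at their common corner. So the block is a square.
\end{itemize}
Finally, a site labelled $\downarrow$ is mobile exactly when the site below it
is a head of kind $\sf A$.

Call a grounded head $p$ of kind $\sf A$ an {\it anchor}. By the rules above,
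an anchor has a {\it scale} $k\in\{32,32^2,\dots\}$. With $m:=3^k$ and
$L:=4^k$, the anchor and its ancestors form the following shape. There is an
$\sf A$-block with $k$ rows and $m$ columns, whose top right corner is $p$.
To its left is a $k\times k$ $\sf J$-block. Above and below the latter are a
$\sf U$-block and a $\sf D$-block, each with $k$ columns and $L$ rows. In
particular:
\begin{itemize}
\item the sites $p-(i,0)$ with $0\le i<m$ have kind $\sf A$;
\item the sites $p+(-m,j)$ with $|j|\le L$, which we call the {\it wall} of
$p$, have kind $\sf J$, $\sf U$ or $\sf D$, and only the one with $j=0$ is a
head of kind $\sf J$.
\end{itemize}
Conversely, for each such $k$ this shape can be labelled so that all its
$O(k4^k)$ sites are grounded. For $p=(m,0)$ it is disjoint from $\Lambda_m$.
Adding the tree of Lemma \ref{tree}, with the label $\downarrow$ at its root,
proves (ii).

We turn to (i). Every grounded tree site descends from a site $p+(0,1)$, where
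$p$ is an anchor. Each step of the descent moves one column to the left and at
most one row up. The $m$-th step would land on the wall of $p$, which contains
no tree site. So all these descendants lie in the square
$p+[1-m,0]\times[1,m]$.

Next, let $p$ and $p'$ be anchors of the same scale, with
$0\le p_1'-p_1<m$ and $|p_2-p_2'|<L$. The site $(p_1'-m,p_2)$ belongs to the
wall of $p'$. If $p_1'>p_1$, it also belongs to the $\sf A$-block of $p$, which
is impossible. If $p_1'=p_1$, it is the $\sf J$-head of $p$, so $p=p'$. Hence
a rectangle with $m$ columns and $L$ rows contains at most one anchor of this
scale.

Now let $n=4^k$ and $|\zeta|<n^3$. An anchor of scale $k'$ has at least
$4^{k'}$ ancestors, so $k'<3k$. Since $k$ and $k'$ are powers of $32$, it
follows that $k'\le k$. Thus $m=3^{k'}$ and $L=4^{k'}$ are at most $n$. The
anchors of scale $k'$ that have tree descendants in $\Lambda_n$ lie in a square
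of side $2n$, so there are at most $9n^2/(mL)$ of them. Each has at most $m^2$
tree descendants. Therefore
\[
g_n(\zeta)\le9n^2\sum_{k'\ge32}(3/4)^{k'}=36\,(3/4)^{32}n^2<n^2/8 .
\]
This proves (i).
\epf

\end{document}
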